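\documentclass[10pt]{llncs}
\usepackage{a4wide,cite,amsmath,amssymb}
\DeclareMathOperator{\Csp}{CSP}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\OR}{OR}
\newcommand{\QQ}{(\mathbb Q,<)}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title{Datalog and Tractability \\ for Infinite Templates without Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
For finite templates it is known which constraint satisfaction problems (CSPs) are solved by Datalog and which are tractable. We study both questions for $\omega$-categorical templates that do not pp-construct $\QQ$; these include all templates without the strict order property. The CSP of such a template is solved by Datalog if and only if the template is locally determined and does not pp-construct linear equations over a finite field. Here, locally determined means that locally compatible choices of orbits guarantee a solution, which holds for every finitely bounded homogeneous core. We also show that if such a template is locally determined and its core has a Ramsey expansion, then the CSP is in P unless the template pp-constructs $K_3$. This proves the Bodirsky--Pinsker conjecture for all finitely bounded homogeneous cores that have a Ramsey expansion and lack the strict order property. The main tool is an absorption theorem for $\omega$-categorical structures.
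\end{abstract}

\section{Introduction}
Many computational problems ask whether values can be chosen for finitely many variables so that a list of local conditions is met. The available values and conditions are described by a structure $\Gamma$ with a finite relational signature, the \emph{template}.

\medskip
\noindent{\bf CSP($\Gamma$)}\\
INSTANCE: A finite structure $A$ with the signature of $\Gamma$.\\
QUESTION: Does $A$ map homomorphically to $\Gamma$?
\medskip

If $\Gamma$ \emph{pp-constructs} the triangle $K_3$ (definitions are in Section~\ref{sect:defs}), then $\Csp(\Gamma)$ is NP-hard. Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk} proved that all other finite templates have a CSP in P. Bodirsky and Pinsker conjectured the same for first-order reducts of finitely bounded homogeneous structures (see~\cite{BPP}). The conjecture has been confirmed for the reducts of $\QQ$~\cite{BodKara}, of homogeneous graphs~\cite{Schaefer,BMPP}, of unary structures~\cite{BodMot}, of the random tournament~\cite{Smooth} and of certain hypergraphs~\cite{MNP}, and for the logic MMSNP~\cite{MMSNP}, among other cases. These proofs use the combinatorics of the structures at hand. For general finitely bounded homogeneous cores, Dorochko and Wrona~\cite{DW} recently obtained a dichotomy between first-order definability and L-hardness.

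\paragraph{Datalog.}
The CSP of a finite template is solved by Datalog if and only if the template does not pp-construct linear equations over a finite field~\cite{BKwidth}. Bodirsky and Dalmau~\cite{BD} developed the theory of Datalog for $\omega$-categorical templates, and left open a corresponding characterization. Such characterizations are known for particular families~\cite{Smooth,MNP,BR}. The finite criterion itself is false in general: $(\mathbb Q;\, x>\min(y,z))$ does not pp-construct linear equations, and its CSP is not solved by Datalog~\cite{BR}.

This example is built from an order. It is natural to hope that templates without the \emph{strict order property} behave like finite ones (see~\cite{Sheep}). However, the standard reduction to finite templates~\cite{BodMot} can turn a tractable problem into an NP-hard one already for hypergraphs~\cite{MNP}.

\paragraph{Results.}
We consider $\omega$-categorical templates $\Gamma$ that do not pp-construct $\QQ$. These include all templates without the strict order property, and in particular the stable and the simple ones. Call $\Gamma$ \emph{locally determined} if, for some $r$, an instance is satisfiable as soon as orbits of the core of $\Gamma$ can be assigned to all $r$-tuples of variables, compatibly with each other and with the constraints. Finitely bounded homogeneous cores and their first-order expansions have this property. We prove the following.
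\begin{itemize}
\item $\Csp(\Gamma)$ is solved by Datalog if and only if $\Gamma$ is locally determined and does not pp-construct linear equations over a finite field (Theorem~\ref{thm:datalog} in Section~\ref{sect:width}).
\item If $\Gamma$ is locally determined and its core has a Ramsey expansion, then either $\Gamma$ pp-constructs $K_3$ and $\Csp(\Gamma)$ is NP-complete, or $\Csp(\Gamma)$ is in P (Theorem~\ref{thm:dichotomy} in Section~\ref{sect:tract}).
\end{itemize}
Hence, among the finitely bounded homogeneous cores with a Ramsey expansion, only those that pp-construct $\QQ$ could violate the conjecture. We do not prove the full conjecture; Section~\ref{sect:disc} says what is left.

The proofs have two parts. The first is an $\omega$-categorical version of the absorption theorem of Barto and Kozik~\cite{BKabs} (Section~\ref{sect:abs}). It borrows central relations from~\cite{Zhuk} and essential relations from~\cite{BKazda}, and our blockers are modeled on cube term blockers~\cite{MMM}. The idea of deriving disjunctions on orbits from central relations is also used in the loop lemmas of~\cite{BBKMP,BKNP}.

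The second part shows that any consistency test with a few closure properties is strong enough to fix all orbits (Section~\ref{sect:tests}). In the absence of linear equations, the existential pebble game is such a test. For the dichotomy we replace sets of orbits by the free algebras they generate in a variety with a Siggers term, and call the algorithm of Bulatov or Zhuk once. Relaxations by free structures come from promise constraint satisfaction~\cite{BBKO,DO}; see~\cite{Takhanov} for a related use of Siggers operations.

\section{Definitions and basic facts}
\label{sect:defs}
Throughout, $\Gamma$ is an $\omega$-categorical (possibly finite) structure with domain $D$ and a finite relational signature. Thus $\Aut(\Gamma)$ is \emph{oligomorphic}: it has finitely many orbits on each $D^n$.

\begin{lemma}[of~\cite{BD}]\label{lem:compact}
A countable structure maps homomorphically to an $\omega$-categorical structure if all its finite substructures do.
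\end{lemma}

\subsection{Cores and pp-constructions}
A \emph{polymorphism} is a homomorphism from $\Gamma^n$ to $\Gamma$. A non-empty relation is primitive positive (pp) definable in $\Gamma$ if and only if all polymorphisms preserve it~\cite{BN}. We call $\Gamma$ a \emph{core} (short for model-complete core) if every endomorphism agrees with an automorphism on each finite set. Every $\Gamma$ is homomorphically equivalent to a unique core, which is $\omega$-categorical, and in a core all orbits of tuples are pp-definable~\cite{Cores}. If $\Gamma$ is a core and $c$ is a finite tuple, then the expansion $(\Gamma,c)$ by the singletons of the entries of $c$ is a core.

We say that $\Gamma$ \emph{pp-constructs} $\Delta$ if $\Delta$ is homomorphically equivalent to a structure on some $D^n$ whose relations are pp-definable in $\Gamma$. This notion is transitive, includes pp-interpretations and the passage from a core $\Gamma$ to $(\Gamma,c)$, and yields a polynomial-time reduction from $\Csp(\Delta)$ to $\Csp(\Gamma)$~\cite{BOP}. The graph $K_3$ pp-constructs every finite structure. For a prime $p$, let $E_p=(\mathbb Z_p;\,x+y=z,\,x=1)$.

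From now on $\Gamma$ is a core, unless stated otherwise.

\subsection{Algebras}
An \emph{algebra over $c$} is a quotient of a non-empty relation by an equivalence relation, both pp-definable in $(\Gamma,c)$. Its operations are those induced by the polymorphisms of $(\Gamma,c)$. If $c$ is not mentioned, it is empty. Algebras over $c$ are closed under finite products, quotients and subalgebras. Subalgebras are non-empty, and we write $Y\le X$. A relation $R\le X^n$ is \emph{subdirect} if it projects onto $X$ in each coordinate.

Automorphisms are among the operations, so subalgebras are unions of orbits. Hence an algebra has finitely many subalgebras and congruences, and there are finitely many homomorphisms between two algebras. In particular, every algebra over $c$ has a largest finite quotient. As $\Gamma$ is a core, \emph{every orbit is a subalgebra}. Finally, $\Gamma$ pp-constructs every structure whose domain is an algebra over some $c$ and whose relations are subalgebras of its powers.

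\subsection{Order}
An $\omega$-categorical structure has the \emph{strict order property} if it defines a partial order on tuples that has an infinite chain. A structure that pp-constructs $\QQ$ defines an acyclic digraph with an infinite path. The transitive closure of this digraph is definable as well, so the structure has the strict order property. We use the absence of $\QQ$ only through the next lemma.

\begin{lemma}\label{lem:nsop}
Suppose that $\Gamma$ does not pp-construct $\QQ$. Let $X$ be an algebra and let $R\le X^2$ be transitive. If $(x,y)\in R$ and $x,y$ lie in the same orbit, then $(y,x)\in R$ and $(x,x)\in R$.
\end{lemma}
\begin{proof}
Let $y=\alpha x$ with $\alpha\in\Aut(\Gamma)$, and let the tuple $t$ represent $x$. The orbit $E$ of $(t,\alpha t)$ is a pp-definable digraph with an infinite walk. Only finitely many of its powers under composition are distinct, so one of them is transitive. If $E$ were acyclic, this power would be a strict partial order with an infinite chain. It would map to $\QQ$ by a linear extension, and $\QQ$ would map to it by Lemma~\ref{lem:compact}. So $E$ has a cycle, and since $E$ is an orbit, $(t,\alpha t)$ lies on one. All edges of $E$ represent pairs in $R$, and the claim follows by transitivity.
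\qed\end{proof}

\subsection{The existential pebble game and local solutions}
Let $V$ be a finite set. A \emph{system} $\cX$ consists of sets $X_K\subseteq D^K$, for $K\subseteq V$, such that restriction maps $X_L$ into $X_K$ whenever $K\subseteq L$. It is \emph{algebraic over $c$} if all $X_K$ are preserved by the polymorphisms of $(\Gamma,c)$. It is a \emph{$k$-strategy} if, for all $K\subseteq L$ with $|L|\le k$, the set $X_L$ is non-empty and restricts onto $X_K$.

The partial homomorphisms from an instance $A$ to $\Gamma$ form an algebraic system $\cX(A)$. The $k$-strategies contained in it are the winning strategies of Duplicator in the existential $k$-pebble game.

\begin{theorem}[of~\cite{BD}]\label{thm:BD}
$\Csp(\Gamma)$ is solved by a Datalog program if and only if, for some $k$, every instance $A$ such that $\cX(A)$ contains a $k$-strategy is satisfiable.
\end{theorem}

\begin{definition}
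An \emph{$r$-local solution} of $A$ is a system $\cS\subseteq\cX(A)$ in which every $S_K$ with $|K|\le r$ is a single orbit. The core $\Gamma$ is \emph{locally determined} if, for some $r$, every instance with an $r$-local solution is satisfiable. An arbitrary template is locally determined if its core is.
\end{definition}

Note that an $r$-local solution is an $r$-strategy. A structure with a finite relational signature is \emph{homogeneous} if isomorphisms between finite substructures extend to automorphisms. It is \emph{finitely bounded} if its finite substructures are described by finitely many forbidden ones.

\begin{proposition}[cf.~\cite{BodMot}]\label{prop:fb}
If the core $\Gamma$ has the same automorphisms as a finitely bounded homogeneous structure $\Delta$, then $\Gamma$ is locally determined.
\end{proposition}
\begin{proof}
Let $r\ge3$ exceed all arities of $\Gamma$ and $\Delta$ and the sizes of the forbidden structures. An $r$-local solution defines an equivalence relation on the variables, and a structure with the signature of $\Delta$ on the classes. This structure has no forbidden substructure, so it embeds into $\Delta$. By homogeneity the resulting assignment lies in the prescribed orbits, and so it is a solution.
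\qed\end{proof}

\subsection{Ramsey expansions}
A topological group is \emph{extremely amenable} if each of its continuous actions on a non-empty compact space has a fixed point. We say that $\Gamma$ \emph{has a Ramsey expansion} if $\Aut(\Gamma)$ has a closed, oligomorphic, extremely amenable subgroup $H$. By~\cite{KPT}, this means that $\Gamma$ has an $\omega$-categorical expansion with the Ramsey property. The stabilizers $H_c$ of finite tuples, and finite products of them, are extremely amenable too~\cite{KPT,BPT}. The canonization theorem therefore gives the following.

\begin{theorem}[of~\cite{BPT,BPcan}]\label{thm:canon}
Let $h\colon D^m\to D$ and let $c,c_1,\dots,c_m$ be finite tuples. There is a map $h'\colon D^m\to D$ such that
\begin{enumerate}
\item on each finite set, $h'$ agrees with a map $\beta h(\alpha_1x_1,\dots,\alpha_mx_m)$, where $\beta\in H_c$ and $\alpha_i\in H_{c_i}$;
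\item for tuples $t_1,\dots,t_m$ of equal length, the $H_c$-orbit of $h'(t_1,\dots,t_m)$ depends only on the $H_{c_i}$-orbits of the $t_i$.
\end{enumerate}
\end{theorem}

\section{State of the art for finite domains}
An operation of arity $n\geq2$ is \emph{cyclic} if $f(x_1,\dots,x_n)=f(x_2,\dots,x_n,x_1)$. A \emph{Siggers operation} satisfies $s(x,y,x,z,y,z)=s(y,x,z,x,z,y)$.

\begin{theorem}[of~\cite{Siggers,BKabs,BOP,Bulatov,Zhuk}]\label{thm:finite}
For a finite structure $T$ the following are equivalent.
\begin{enumerate}
\item $T$ does not pp-construct $K_3$.
\item $T$ has a Siggers polymorphism.
\item $T$ has a cyclic polymorphism.
\item $T$ has a cyclic polymorphism of every prime arity $p>|T|$.
\end{enumerate}
If they hold, then $\Csp(T)$ is in P. Items 2--4 are also equivalent for the term operations of an arbitrary finite algebra.
\end{theorem}

An instance is \emph{arc consistent} on non-empty sets $U_v$ of values if each constraint, restricted to these sets, projects onto $U_v$ for each of its variables $v$. It is \emph{singleton arc consistent} if for every variable $v$ and every value $t$ in its domain there are such sets with $U_v=\{t\}$.

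\begin{theorem}[of~\cite{BKwidth,Kozik}]\label{thm:sac}
If a finite structure $T$ pp-constructs no $E_p$, then every singleton arc consistent instance of $\Csp(T)$ is satisfiable.
\end{theorem}

We also apply these theorems to instances whose variables range over different finite algebras. To do so, let every variable range over the product of these algebras, and replace each constraint by its preimage under the projections. This does not affect satisfiability, and it preserves singleton arc consistency.

\begin{corollary}\label{cor:cyclic}
Suppose that $\Gamma$ does not pp-construct $K_3$. If $F$ is a finite algebra over $c$ and $p>|F|$ is prime, then some $p$-ary polymorphism of $(\Gamma,c)$ is cyclic on $F$.
\end{corollary}
\begin{proof}
The $p$-ary operations of $F$ form a subalgebra of $F^{F^p}$. Every $p$-ary operation preserving this relation belongs to it. Apply Theorem~\ref{thm:finite}.
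\qed\end{proof}

\section{Absorption for $\omega$-categorical structures}
\label{sect:abs}
In this section and the next, \emph{the core $\Gamma$ pp-constructs neither $K_3$ nor $\QQ$}.

\subsection{Relations on orbits}
For an algebra $X$, let $[X]$ be its finite set of orbits. We identify subalgebras of $X$ with subsets of $[X]$. For $R\le X^n$, let $[R]\subseteq[X]^n$ be obtained by replacing each entry of each tuple by its orbit. These relations, and the empty ones, are called \emph{realized}.

Realized relations need not be closed under intersection. They are closed under projection and under restricting a coordinate to a subalgebra. Since orbits are subalgebras, they are closed under taking \emph{sections}, that is, fixing the values of some coordinates and deleting these coordinates. They are also closed under composing one coordinate with a realized binary relation, and $[R\circ S]=[R]\circ[S]$. The reason is that if $(o,o')\in[S]$, then \emph{every} element of $o$ has an $S$-successor in $o'$. We compose relations from left to right.

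For $F\subseteq[X]$, let $\OR_n(F)$ be the set of tuples in $[X]^n$ with at least one entry in $F$.

\begin{definition}
Let $B$ be a proper subalgebra of $X$. A relation $R\le X^n$ is \emph{$B$-essential} if it is disjoint from $B^n$ and, for each coordinate, contains a tuple with all other entries in $B$. We call $B$ \emph{absorbing} if the arities of $B$-essential relations are bounded.
\end{definition}

For finite idempotent algebras this is the usual notion~\cite{BKazda}. Restricting one coordinate of a $B$-essential relation to $B$ and deleting it gives a $B$-essential relation again. So if $B$ is not absorbing, there are $B$-essential relations of all arities.

\subsection{Clauses}
We first show that Boolean clauses cannot all be realized. This is not immediate, since tuples that witness different combinations of orbits need not have any entries in common.

\begin{proposition}\label{prop:clauses}
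No algebra $Z$ has a partition into subalgebras $Z_0,Z_1$ such that $\OR_3(Z_1)$ and $\OR_2(Z_0)$ are realized.
\end{proposition}
\begin{proof}
Suppose that $[S]=\OR_3(Z_1)$ and $[N]=\OR_2(Z_0)$. Passing to a subalgebra, we may assume that no proper subalgebra of $Z$ meets both parts. Let $T_{ij}$ be the projection to coordinates $i,j$ of the tuples of $S$ whose remaining entry is in $Z_0$. Then $[T_{ij}]=\OR_2(Z_1)$.

\smallskip\noindent\emph{Step 1: an order.}
Call $R\le Z^2$ \emph{monotone} if it is subdirect and has no pair in $Z_1\times Z_0$. There are finitely many monotone relations and they are closed under composition, so each has a transitive power. A transitive monotone relation has an infinite forward walk in $Z_1$ and an infinite backward walk in $Z_0$. By Lemma~\ref{lem:nsop} it has loops in both parts. The elements with a loop form a subalgebra, so the relation is reflexive. Thus every monotone relation has a reflexive power.

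The composition of all reflexive monotone relations is the largest such relation, and hence a preorder $\preceq$. The relation $[N\circ T_{12}]$ contains all pairs of orbits outside $Z_1\times Z_0$. So do its powers, and therefore so does $[\preceq]$. Let $x\preceq y$ lie in the same part. There is $x'\succeq y$ in the orbit of $x$. Lemma~\ref{lem:nsop} gives $x'\preceq x$, so $y\preceq x$.

Factor $Z$ by the congruence ${\preceq}\cap{\succeq}$. Everything said so far remains true, as monotone relations on the quotient have monotone preimages. Now $Z_0$ and $Z_1$ are single orbits, $\preceq$ is a partial order, and its strict part $\prec$ is a non-empty subset of $Z_0\times Z_1$.

\smallskip\noindent\emph{Step 2: negations.}
Let $T\le Z^2$ be subdirect with no pair in $Z_0^2$. Let $T'$ and $N'$ consist of the pairs of $T$ and $N$ with entries in different parts. The relation $N\circ T$ is monotone; choose $m$ such that $(N\circ T)^m$ is reflexive. This power is contained in $\preceq$, so on each part it is the identity. A walk witnessing a pair within one part must alternate between the parts. (Read it forwards for $Z_1$, and backwards for $Z_0$.) Hence $(N'\circ T')^m$ is the identity. By the same argument for $N^{-1}$ and $T^{-1}$, a power of $T'\circ N'$ is the identity. So $T'$ is the graph of a bijection $\psi_T$, which exchanges the parts.

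Put $U_T=(N\circ T)^{m-1}\circ N$. This relation has no pair in $Z_1^2$ and contains all pairs $(\psi_Tx,x)$. So $U_T\circ{\succeq}\circ T$ is reflexive and monotone, and thus contained in $\preceq$. In particular,
\begin{equation}\label{eq:neg}
x\succeq x' \text{ and } (x',y)\in T \quad\Longrightarrow\quad \psi_Tx\preceq y .
\end{equation}
It follows that $\psi_T$ reverses the order. So does its inverse $\psi_{T^{-1}}$.

\smallskip\noindent\emph{Step 3: the components of $\prec$ are single edges.}
View $\prec$ as a bipartite graph. Each side is an orbit and $\psi_{T_{12}}$ exchanges the sides, so all vertices have the same degree. Suppose that it is at least two. There are only finitely many orbits of pairs, so the graph is not a forest. Let $w_0,\dots,w_{2k-1}$ be a shortest cycle. After deleting the edge $w_0w_{2k-1}$, the vertex $w_i$ has distance $i$ from $w_0$. Send a vertex at distance $i$ to $w_i$ if $i<2k$, and otherwise to $w_{2k-2}$ or $w_{2k-1}$ according to the parity of $i$. Send all other components to $w_0$. This is an order-preserving retraction onto the cycle.

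Hence $\Gamma$ pp-constructs the poset on the cycle, expanded by all singletons. By Theorem~\ref{thm:finite}, this poset has an idempotent cyclic polymorphism. But a finite connected poset with such a polymorphism has trivial homotopy groups~\cite{LZ}, and the order complex of our poset is a circle. So the degree is one.

\smallskip\noindent\emph{Step 4: a contradiction.}
We claim that there are $a\prec b$ and a ternary polymorphism $f$ with
\begin{equation}\label{eq:f}
f(b,a,a),\ f(a,b,a),\ f(a,a,b)\in Z_0 .
\end{equation}
Take any $a\prec b$. The interval $\{a,b\}$ is an algebra over representatives of $a$ and $b$. By Corollary~\ref{cor:cyclic}, some ternary $f$ is cyclic on it. If $f(b,a,a)=a$ we are done. Otherwise $f(b,b,a)=b$, as $f$ preserves $\preceq$. Since $f$ preserves $U_T$ for $T=T_{12}$, the pair $\psi_Tb\prec\psi_Ta$ then satisfies (\ref{eq:f}).

Since the parts are orbits, $S$ contains tuples
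\[ (a,y_0,z_1),\qquad (b,y,z),\qquad (a,y_1,z_0) \]
with $y,z,y_0,z_0\in Z_0$ and $y_1,z_1\in Z_1$. Applying $\psi_{T_{12}}$ and $\psi_{T_{13}}$ to $a\prec b$ gives $y\prec y_1$ and $z\prec z_1$. From now on let $T=T_{23}$ and $\psi=\psi_T$, so that $\psi y_0=z_1$ and $\psi y_1=z_0$. With exponents denoting repeated arguments, put
\begin{align*}
u_i&=f(y_0^{\,i},y_1^{\,3-i}), & v_i&=f(z_1^{\,i},z_0^{\,3-i}) && (0\le i\le3),\\
u_i'&=f(y_0^{\,i-1},y,y_1^{\,3-i}), & v_i'&=f(z_1^{\,i-1},z,z_0^{\,3-i}) && (1\le i\le3).
\end{align*}
Then $(u_i,v_i)\in T$ and $(v_i,u_i)\in U_T$. By (\ref{eq:f}) we also have $(u_i',v_i')\in T$. Moreover $u'_i\preceq u_{i-1}$ and $v_i'\preceq v_i$. Now (\ref{eq:neg}) gives $\psi u_{i-1}\preceq v_i\succeq\psi u_i$. So all $u_i$ lie in one component. The map $x\mapsto f(x,x,x)$ agrees with an automorphism on $\{y_0,y_1\}$, and therefore $y_0$ and $y_1$ lie in one component. Thus $y_0\prec y_1$ and $z_0\prec z_1$. By Step~3, $y=y_0$ and $z=z_0$.

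Hence $(u_i,v_{i-1})=(u_i',v_i')\in T$. So $v_{i-1}\in Z_0$ implies $u_i\in Z_1$, which implies $v_i\in Z_0$. Starting from $v_0=f(z_0,z_0,z_0)\in Z_0$ we reach $u_3\in Z_1$. But $u_3=f(y_0,y_0,y_0)\in Z_0$.
\qed\end{proof}

\subsection{Blockers}
\begin{definition}
Let $X$ be an algebra and $\emptyset\ne F\subseteq[X]$. We call $F$ a \emph{blocker} if for every $n$ there is a realized $\sigma$ with $\OR_n(F)\subseteq\sigma\subsetneq[X]^n$. We call $F$ \emph{closed} if for every $n$ and every $e\in[X]\setminus F$ there is a realized $\sigma\supseteq\OR_n(F)$ that misses $(e,\dots,e)$.
\end{definition}

The case $n=1$ shows that closed sets are subalgebras. Proper closed sets are blockers. A homomorphism of algebras maps orbits onto orbits, so preimages of realized relations are realized. Hence a non-empty preimage of a closed set is closed. This applies in particular to the intersection with a subalgebra.

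\begin{lemma}\label{lem:maxblocker}
Let $F$ be a maximal blocker of $X$.
\begin{enumerate}
\item There is an $N$ such that for $n\ge N$, every realized $\sigma$ with $\OR_n(F)\subseteq\sigma\subsetneq[X]^n$ misses, for each $e\notin F$, a tuple with an entry $e$.
\item $F$ is closed.
\end{enumerate}
\end{lemma}
\begin{proof}
If no missing tuple has an entry $e$, then $\sigma\supseteq\OR_n(F\cup\{e\})$. Sections through a missing tuple give such relations in all smaller arities. As $F\cup\{e\}$ is not a blocker, $n$ is bounded. This proves 1.

For 2, take $\sigma$ as in 1 of arity $n+N$, and a missing tuple with as many entries $e$ as possible. If it had fewer than $n$, we could fix these entries and apply 1 to the section, and would find one more. So it has at least $n$, and a section of $\sigma$ is as required.
\qed\end{proof}

\begin{lemma}\label{lem:disjoint}
No algebra has two disjoint closed sets.
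\end{lemma}
\begin{proof}
Let $Z$ be a counterexample with as few orbits as possible. Then no proper subalgebra of $Z$ meets each of two disjoint closed sets. Enlarge one of the two given sets to a maximal blocker. This is a proper closed set, so it is still disjoint from the other. Then enlarge the other in the same way. We obtain disjoint maximal blockers $F_0$ and $F_1$. Put $E=[Z]\setminus F_1$ and fix $o\in F_0$.

Let $\sigma$ be realized with $\OR_n(F_1)\subseteq\sigma\subsetneq[Z]^n$, and let $M\subseteq E^n$ be its complement. A unary section of $\sigma$ through a tuple of $M$ is a proper subalgebra containing $F_1$, so it avoids $F_0$. Therefore \emph{$M$ is closed under replacing entries by elements of $F_0$}.

Let $N\geq 2$ be as in Lemma~\ref{lem:maxblocker} for $F_1$. If $n$ is large, Ramsey's theorem gives $2N$ coordinates such that $M$ has the same projection $L$ to all pairs $i<j$ of them. Fix the other coordinates to $o$. This does not change these projections, so we may assume $n=2N$. We claim that $L=E^2$. Let $e,e'\in E$. Lemma~\ref{lem:maxblocker}, applied to a section, gives a tuple of $M$ with $e$ among its first $N$ entries. Fix these $N$ entries and apply the lemma again to get $e'$ among the last $N$ entries. So $(e,e')\in L$.

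Let $\tau$ be obtained from $\sigma$ by fixing all but three coordinates to $o$. Then $\tau\supseteq\OR_3(F_1)$, and every tuple of $\tau$ with an entry in $F_0$ has an entry in $F_1$. Fixing one more coordinate to $o$ shows that $\OR_2(F_1)$ is realized. By symmetry, so is $\OR_2(F_0)$.

The composition $\OR_2(F_0)\circ\OR_2(F_1)$ is $\rho=(F_0\times[Z])\cup([Z]\times F_1)$, and $\rho\circ\rho=\rho$. Passing to a power, we find a transitive $R\le Z^2$ with $[R]=\rho$. By Lemma~\ref{lem:nsop}, the subalgebra $\{x\mid(x,x)\in R\}$ meets $F_0$ and $F_1$, so it equals $Z$. Hence $\rho$ is reflexive, which means that $[Z]=F_0\cup F_1$. But then $\tau=\OR_3(F_1)$, contradicting Proposition~\ref{prop:clauses}.
\qed\end{proof}

\begin{corollary}\label{cor:blocker}
Every maximal blocker is an absorbing subalgebra.
\end{corollary}
\begin{proof}
A maximal blocker $F$ of $X$ is a proper closed set. If $R\le X^2$ were $F$-essential, the preimages of $F$ under the two projections would be disjoint closed sets of the algebra $R$.
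\qed\end{proof}

\subsection{The absorption theorem}
\begin{theorem}\label{thm:abs}
Let $Q$ be an algebra without absorbing subalgebras, and let $R\le Q^2$ be subdirect. If $[R]$ is connected as a bipartite graph, then $[R]=[Q]^2$.
\end{theorem}
\begin{proof}
A \emph{cylinder on $I$} is the set of all tuples of orbits that have prescribed values on a non-empty set $I$ of coordinates. We first show that for some $k$,
\begin{quote}
$(*)$ every realized relation on $[Q]$ that contains cylinders on $k$ pairwise disjoint sets is full.
\end{quote}
By Corollary~\ref{cor:blocker}, no singleton is a blocker. Using the pigeonhole principle and a section through a missing tuple, we obtain a $k$ for which $(*)$ holds when the sets are singletons. Proceed by induction on the total size of the sets. Suppose that one of them has at least two elements, and that its cylinder prescribes the value $e$ at coordinate $i$. The section $x_i=e$ is full by induction. So the relation contains a cylinder on $\{i\}$, and induction applies again.

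Now suppose that $\rho=[R]$ is not full. We construct a subdirect realized $\beta\subsetneq[Q]^2$ whose \emph{center} $C=\{e\mid\{e\}\times[Q]\subseteq\beta\}$ is non-empty. Replacing $\rho$ by $\rho\circ\rho^{-1}$ repeatedly, we may assume by connectivity that $\rho\circ\rho^{-1}$ is full and $\rho$ is not. If all orbits have a common $\rho$-successor, take $\beta=\rho^{-1}$. Otherwise let $e_1,\dots,e_n$ be a smallest set of orbits without one; then $n\ge3$. Let $Y$ be the subalgebra of common successors of $e_3,\dots,e_n$, and let $\beta$ consist of the pairs that have a common successor in $Y$. This relation is reflexive, misses $(e_1,e_2)$, and has $e_3$ in its center.

Let $[Q]=\{o_1,\dots,o_d\}$, and let $C_j$ be the subalgebra of common $\beta$-predecessors of $o_1,\dots,o_j$. So $C_0=[Q]$, and $C_d=C$ is a proper subalgebra. As $C$ is not absorbing, there is a $C$-essential relation $S$ of arity $k^d$. We show by induction on $j$ that for every set $I$ of $k^j$ coordinates, $[S]$ has a tuple with entries in $C_j$ on $I$ and in $C$ elsewhere. For $j=d$ this is a contradiction.

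For $j=0$ the claim holds because $S$ is essential. Let $|I|=k^{j+1}$, and split $I$ into $k$ sets of size $k^j$. Let $\sigma$ be the set of all $y\in[Q]^I$ for which there is an $x\in[S]$ with
\[ x_i\in C_j \text{ and } (x_i,y_i)\in\beta \text{ for } i\in I, \qquad x_i\in C \text{ for } i\notin I. \]
This relation is realized. By induction it contains a cylinder on each of the $k$ sets, because $\beta$ is subdirect with center $C$. By $(*)$ it contains $(o_{j+1},\dots,o_{j+1})$, and a witness $x$ for this tuple is as required.
\qed\end{proof}

\subsection{Minimal quotients}
Call an algebra \emph{minimal} if it has at least two orbits and each of its proper quotients has only one. Every algebra with at least two orbits has a minimal quotient. A binary relation \emph{has finite degrees} if every element has finitely many successors and predecessors.

\begin{lemma}\label{lem:rect}
Let $Q$ be minimal without absorbing subalgebras, and let $R\le Q^J$ be subdirect, where $J$ is finite. Let $J_1,\dots,J_s$ be a partition of $J$ such that no projection of $R$ to two coordinates from different parts has finite degrees. Then $[R]$ is the product of its projections to $J_1,\dots,J_s$.
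\end{lemma}
\begin{proof}
Every subdirect $T\le Q^2$ is a bijection or satisfies $[T]=[Q]^2$. Indeed, if $T$ is not a bijection, then the transitive closure of $T\circ T^{-1}$ or of $T^{-1}\circ T$ is a congruence other than equality. Its quotient has one orbit. So $[T]$ is connected, and Theorem~\ref{thm:abs} applies.

Call $I\subseteq J$ \emph{free} if $[R]$ projects onto $[Q]^I$, and a \emph{circuit} if it is minimal non-free. Let $I$ be a circuit and let $\sigma$ be the projection of $[R]$ to $I$. Take distinct $i,j\in I$, restrict the other coordinates in $I$ to arbitrary orbits, and project $R$ to $i,j$. The result is subdirect, because $I\setminus\{i\}$ and $I\setminus\{j\}$ are free. So each binary section of $\sigma$ is full or comes from a bijection. In the first case all its unary sections are full, and in the second they are all singletons. One can pass between any two unary sections of $\sigma$ by a sequence of steps, each within one binary section. As $\sigma$ is not full, the second case always holds.

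This has two consequences. In a circuit, the orbit at one coordinate is determined by the orbits at the others. Also, the projection of $R$ to two coordinates of a circuit is a finite union of bijections, so every circuit lies within one part.

Choose a maximal free subset $I_l$ of each $J_l$. The orbits on $I_l$ determine those on $J_l$. The union of the $I_l$ contains no circuit, so it is free. The lemma follows.
\qed\end{proof}

\section{Consistency tests}
\label{sect:tests}
For a system $\cX$ and $a\in X_K$, define the subsystem $\cX^a$ by
\[ X^a_L=\{\,b|_L \mid b\in X_{K\cup L},\ b|_K=a\,\}. \]
If $\cX$ is algebraic, then $\cX^a$ is algebraic over $a$. If $\cX$ is a $2k$-strategy and $|K|\le k$, then $\cX^a$ is a $k$-strategy. When $\cX$ is algebraic over $c$, we write $\pi_K$ for the map from $X_K$ onto its largest finite quotient as an algebra over $c$.

\begin{definition}
A \emph{consistency test} specifies for each $q\ge1$ a class of systems, called \emph{$q$-consistent}, with the following properties. The numbers $q'$ must not depend on $V$.
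\begin{description}
\item[(C0)] Every $(q+1)$-consistent system is $q$-consistent. In a $q$-consistent system, $X_K\ne\emptyset$ for $|K|\le q$.
\item[(C1)] Let $\cX^1,\dots,\cX^m$ be $q$-consistent and let $\cY$ be algebraic over some tuple. If a polymorphism of $\Gamma$ maps $X^1_K\times\dots\times X^m_K$ into $Y_K$ for all $|K|\le q$, then $\cY$ is $q$-consistent.
\item[(C2)] For every $q$ there is a $q'$ such that every $q'$-consistent algebraic system contains a $2q$-strategy $\cS$ for which all $\cS^a$, with $a\in S_K$ and $|K|\le q$, are $q$-consistent.
\item[(C3)] For every $q$ there is a $q'$ such that every $q'$-consistent system that is algebraic over a tuple of length at most $q$ contains a $q$-consistent system $\cZ$ with $\pi_K$ constant on $Z_K$ for all $|K|\le q$.
\end{description}
\end{definition}

\begin{theorem}\label{thm:round}
For every consistency test and every $r$ there is a $q$ such that every instance $A$ for which $\cX(A)$ is $q$-consistent has an $r$-local solution.
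\end{theorem}

Properties (C2) and (C3) lower the level of consistency, so their applications can be nested only to bounded depth. Property (C1) loses nothing, however large $m$ is. We therefore treat all variables at once, with one polymorphism whose arity depends on the instance. Its arguments are provided by the next lemma.

\begin{lemma}\label{lem:blocks}
Let $\cS$ be a $2k$-strategy, and let $Y_K$ be the closure of $S_K$ under the polymorphisms of $(\Gamma,c)$. Then $\cY$ is a $2k$-strategy. Moreover, there are members $a_1,\dots,a_m$ of $\cS$, with domains of size at most $k$, such that the sets $\Omega_K=S^{a_1}_K\times\dots\times S^{a_m}_K$ satisfy the following for all $|L|\le k$.
\begin{enumerate}
\item For $K\subseteq L$, restriction maps $\Omega_L$ onto $\Omega_K$.
\item For every $b\in Y_L$ there is an $m$-ary polymorphism $h$ of $(\Gamma,c)$ such that $h(\omega)=b|_K$ for all $K\subseteq L$ and all $\omega\in\Omega_K$.
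\end{enumerate}
\end{lemma}
\begin{proof}
Polymorphisms commute with restriction, so $\cY$ is a $2k$-strategy. For each $|L|\le k$, list one element of $S_L$ from each orbit of $\Aut(\Gamma,c)$ that meets $S_L$. Item 1 holds since each $\cS^{a_i}$ is a $k$-strategy. The $a_i$ with domain $L$ generate $Y_L$, and they satisfy $S_K^{a_i}=\{a_i|_K\}$ for $K\subseteq L$. This gives item 2.
\qed\end{proof}

\begin{lemma}\label{lem:reduce}
Fix a consistency test, a number $r$ and a minimal algebra $Q$. For every $q$ there is a $q'$ such that every $q'$-consistent algebraic system $\cX$ contains a $q$-consistent algebraic system $\cX'$ with $\varphi(X'_K)\ne Q$ for all $|K|\le r$ and all homomorphisms $\varphi\colon X_K\to Q$.
\end{lemma}
\begin{proof}
If $Q$ has an absorbing subalgebra, fix one, $B$, and let $n\ge3$ exceed the arity of every $B$-essential relation. Otherwise let $n=3$. We may assume $q\ge nr$. Let $q_1\ge q$ be given by (C3) for $q$, and let $q'$ be given by (C2) for $q_1$. Take $\cS\subseteq\cX$ as in (C2). Apply Lemma~\ref{lem:blocks} with $k=nr$ and empty $c$ to get $\cY\subseteq\cX$ and the sets $\Omega_K$.

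A \emph{position} $P$ consists of a set $K_P$ of at most $r$ variables and a surjective homomorphism $\varphi_P\colon Y_{K_P}\to Q$. There are finitely many positions. For a set $W$ of at most $n$ positions, put $L=\bigcup_{P\in W}K_P$ and
\[ R_W=\{\,(\varphi_P(b|_{K_P}))_{P\in W}\mid b\in Y_L\,\}\le Q^W . \]
As $\cY$ is a strategy, $R_W$ is subdirect and projects onto $R_{W'}$ for $W'\subseteq W$.

We shall find proper subalgebras $B_P$ of $Q$ and a polymorphism $h$ with
\begin{equation}\label{eq:goal}
\varphi_P(h(\omega))\in B_P\qquad\text{for all positions $P$ and all }\omega\in\Omega_{K_P}.
\end{equation}
In Case 2 below we first add further $q$-consistent subsystems of $\cY$ as factors of $\Omega$. Given (\ref{eq:goal}), let $X'_L$ consist of all $b\in Y_L$ with $\varphi_P(b|_{K_P})\in B_P$ whenever $K_P\subseteq L$. This system is algebraic, it is $q$-consistent by (C1), and it proves the lemma.

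Condition (\ref{eq:goal}) asks for a homomorphism from an expansion of a power of $\Gamma$ to a first-order expansion of $\Gamma$. By Lemma~\ref{lem:compact} it suffices to satisfy it on each finite set $J$ of pairs $(P,\omega)$. Let $R^J\le Q^J$ consist of the tuples $(\varphi_P(h(\omega)))_{(P,\omega)\in J}$, where $h$ ranges over the polymorphisms of the right arity. Item 2 of Lemma~\ref{lem:blocks} gives the following.
\begin{quote}
$(**)$ For every $t\in R_W$, some tuple of $R^J$ has the entry $t_P$ at all coordinates $(P,\omega)$ with $P\in W$.
\end{quote}

\noindent\emph{Case 1: $Q$ has the absorbing subalgebra $B$.}
Let $M$ be a maximal set of positions such that $R_W$ meets $B^W$ for all $W\subseteq M$ with $|W|<n$. Put $B_P=B$ for $P\in M$. If $J$ only involves positions from $M$, then $R^J$ meets $B^J$. Indeed, for a minimal counterexample $J$ the relation $R^J$ would be $B$-essential, so $|J|<n$, contradicting $(**)$. Hence some $h$ satisfies (\ref{eq:goal}) for all $P\in M$.

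Let $P\notin M$. By maximality there is $W\subseteq M$ with $|W|\le n-2$ such that no tuple of $R_{W\cup\{P\}}$ lies entirely in $B$. Let $B_P$ be the set of entries at $P$ of those tuples that lie in $B$ on $W$. This is a subalgebra disjoint from $B$. By item 1 of Lemma~\ref{lem:blocks}, each $\omega\in\Omega_{K_P}$ extends to the variables of $W$. So the same $h$ satisfies (\ref{eq:goal}) at $P$.

\smallskip\noindent\emph{Case 2: $Q$ has no absorbing subalgebra.}
Call two positions equivalent if they are equal or if $R_{\{P,P'\}}$ has finite degrees. The relations $R_W$ with $|W|=3$ show that this is transitive. For each class $N$, choose $P_0\in N$ and $a\in S_{K_{P_0}}$. The system $\cY^a$ is algebraic over $a$ and contains $\cS^a$, so it is $q_1$-consistent by (C1). For $P\in N$, the image of $Y^a_{K_P}$ under $\varphi_P$ is finite. By (C3) there is a $q$-consistent $\cZ^N\subseteq\cY^a$ on which each $\varphi_P$ with $P\in N$ has a constant value $z_P$. Let $B_P$ be the orbit of $z_P$. It is a proper subalgebra of $Q$.

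Add all the systems $\cZ^N$ as factors of $\Omega$. Statement $(**)$ remains true, since $h$ may ignore the new arguments. It shows that $R^J$ is subdirect. It also shows that the projection of $R^J$ to coordinates $(P,\omega)$ and $(P',\omega')$, with $P,P'$ inequivalent, contains $R_{\{P,P'\}}$ and so does not have finite degrees. For each class $N$, taking for $h$ the projection to the argument $\cZ^N$ satisfies (\ref{eq:goal}) for all $P\in N$. By Lemma~\ref{lem:rect}, a single tuple of $R^J$ satisfies it for all classes.
\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:round}]
Choose a minimal quotient of each of the finitely many subalgebras of $D,\dots,D^r$ that have at least two orbits. In one \emph{round}, apply Lemma~\ref{lem:reduce} once for each of these quotients. During a round, every $X_K$ with $|K|\le r$ that has at least two orbits loses one. So after as many rounds as there are orbits on $D^r$, all these sets are single orbits. The number of applications of the lemma depends only on $\Gamma$ and $r$. Hence we can choose $q$ so that the last system is still $r$-consistent.
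\qed\end{proof}

\section{Bounded width}
\label{sect:width}
\begin{proposition}\label{prop:pebble}
Suppose that the core $\Gamma$ pp-constructs no $E_p$. Call a system $q$-consistent if it contains a $q$-strategy. This is a consistency test.
\end{proposition}
\begin{proof}
Property (C0) is clear. The image of $q$-strategies under an operation is a $q$-strategy, which gives (C1). Property (C2) holds with $q'=2q$.

For (C3), let $\cX$ be algebraic over $c$ and contain a $4q$-strategy. Apply Lemma~\ref{lem:blocks} with $k=2q$. For $|K|\le q$ let $F_K=\pi_K(Y_K)$, a finite algebra over $c$. We define a finite instance. It has a variable $(K,x)$ with domain $F_K$ for each $x\in F_K^m$ obtained by applying $\pi_K$ to the entries of some $\omega\in\Omega_K$. Any two variables with the same $K$ are constrained to be equal. One further constraint, on all variables, consists of the assignments $(K,x)\mapsto h(x)$, where $h$ is an $m$-ary polymorphism of $(\Gamma,c)$. All constraints are subalgebras of products of the $F_K$.

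This instance is singleton arc consistent. Given $K$ and $t\in F_K$, assign to the variables $(L,x)$ the non-empty set
\[ U_L=\{\,\pi_L(b|_L)\mid b\in Y_{K\cup L},\ \pi_K(b|_K)=t\,\}. \]
Then $U_K=\{t\}$, and the equality constraints are arc consistent. For $b$ as in the definition of $U_L$, take $h$ from item 2 of Lemma~\ref{lem:blocks}. It gives the value $\pi_L(b|_L)$ to all variables $(L,x)$. It gives a value in $U_M$ to every variable $(M,x)$, because each $\omega\in\Omega_M$ extends to $\Omega_{K\cup M}$ and $h$ is constantly $b|_K$ on $\Omega_K$.

By Theorem~\ref{thm:sac} the instance has a solution. So for some $h$, each $\pi_K$ with $|K|\le q$ is constant on $Z_K=h(\Omega_K)$. The system $\cZ$ is a $q$-strategy contained in $\cX$.
\qed\end{proof}

\begin{theorem}\label{thm:datalog}
Let $\Gamma$ be an $\omega$-categorical structure with a finite relational signature, not necessarily a core, that does not pp-construct $\QQ$. Then the following are equivalent.
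\begin{enumerate}
\item $\Csp(\Gamma)$ is solved by a Datalog program.
\item $\Gamma$ is locally determined and pp-constructs no $E_p$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may replace $\Gamma$ by its core. Assume 1. A $k$-local solution is a $k$-strategy, so $\Gamma$ is locally determined by Theorem~\ref{thm:BD}. Solvability by Datalog is preserved by pp-constructions and fails for $\Csp(E_p)$~\cite{FV,ABD,BR}. This gives 2.

Assume 2. Then $\Gamma$ does not pp-construct $K_3$. Let $r$ witness that $\Gamma$ is locally determined. By Proposition~\ref{prop:pebble} and Theorem~\ref{thm:round} there is a $q$ such that every instance with a $q$-strategy has an $r$-local solution, and hence a solution. Now 1 follows from Theorem~\ref{thm:BD}.
\qed\end{proof}

\section{Tractability}
\label{sect:tract}
In Sections~\ref{sect:diagrams} and~\ref{sect:algtest}, $\Gamma$ is a core that does not pp-construct $K_3$ and has a Ramsey expansion, given by $H\le\Aut(\Gamma)$.

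\subsection{Diagrams and free algebras}
\label{sect:diagrams}
Let $\mathcal V_m$ be the variety generated by all sets of size at most $m$ equipped with one Siggers operation. It is generated by a single finite algebra. By Theorem~\ref{thm:finite} it has cyclic terms of all sufficiently large prime arities. Let $W_m(S)$ be the free algebra of $\mathcal V_m$ over a finite set $S$. It is finite, it is empty if $S$ is empty, and each map $S\to S'$ induces a homomorphism $W_m(S)\to W_m(S')$.

For $u\in W_m(S)$ and $u'\in W_m(S')$, define $u\otimes u'\in W_m(S\times S')$ as follows: in $u$, substitute for each generator $x$ the image of $u'$ under the map induced by $y\mapsto(x,y)$. This product commutes with the homomorphisms induced by maps on $S$ and on $S'$.

A \emph{diagram} $T$ of rank $k$ consists of finite sets $T_K$, for $K\subseteq V$ with $|K|\le k$, and restriction maps $T_L\to T_K$, for $K\subseteq L$, that compose as restrictions do. A \emph{morphism} of diagrams is a family of maps that commutes with restriction. A \emph{cyclic operation} of $T$ is a morphism $T^p\to T$ that is cyclic on each $T_K$. A \emph{solution} of $T$ is a family of elements $t_K\in T_K$ compatible with restriction. We call $T$ \emph{$m$-solvable} if the diagram of the sets $W_m(T_K)$ has a solution.

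\begin{lemma}\label{lem:diagram}
\begin{enumerate}
\item A diagram that has a solution, or is $(m+1)$-solvable, is $m$-solvable.
\item If $T^1,\dots,T^n$ are $m$-solvable and there is a morphism $T^1\times\dots\times T^n\to T$, then $T$ is $m$-solvable.
\item If $T$ is $m$-solvable, has a cyclic operation, and $|T_K|\le m$ for all $K$, then $T$ has a solution.
\end{enumerate}
\end{lemma}
\begin{proof}
For 1, use the natural maps $S\to W_m(S)$ and $W_{m+1}(S)\to W_m(S)$. For 2, multiply the solutions with $\otimes$ and apply the induced map. For 3, the cyclic operation makes $\prod_KT_K$ a non-empty finite algebra. It has a Siggers term by Theorem~\ref{thm:finite}. With this term each $T_K$ lies in $\mathcal V_m$, and restrictions are homomorphisms. So the evaluation maps $W_m(T_K)\to T_K$ form a morphism.
\qed\end{proof}

\subsection{An algebraic consistency test}
\label{sect:algtest}
If a system $\cX$ is invariant under $H_c$, then the sets $X_K/H_c$ of $H_c$-orbits form a diagram $\cX/H_c$ of any rank we choose.

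\begin{proposition}\label{prop:algtest}
Call $\cX$ $q$-consistent if, for some finite tuple $c$, it is invariant under $H_c$ and the diagram $\cX/H_c$ of rank $q$ is $q$-solvable. This is a consistency test.
\end{proposition}
\begin{proof}
Property (C0) follows from Lemma~\ref{lem:diagram}.

\smallskip\noindent\emph{(C1).}
Let $c_i$ witness that $\cX^i$ is $q$-consistent, and let $\cY$ be algebraic over $c$. The map $h'$ from Theorem~\ref{thm:canon} still sends $X_K^1\times\dots\times X^m_K$ into $Y_K$. It induces a morphism from the product of the $\cX^i/H_{c_i}$ to $\cY/H_c$. So $\cY/H_c$ is $q$-solvable. In particular, taking the identity for $h$, we see that $\cX/H_c$ is $q$-solvable whenever $\cX$ is $q$-consistent and algebraic over $c$.

\smallskip\noindent\emph{(C2).}
Let $\cX$ be algebraic and let $T=\cX/H$, of rank $2q$. Define a diagram $U$ of the same rank. An element of $U_L$ consists of a non-empty set $E\subseteq T_L$ and, for all $K\subseteq L$ and $t\in E|_K$, an element
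\[ u^{K,t}\in W_q(\{e\in E\mid e|_K=t\}). \]
To restrict to $L'\subseteq L$, restrict $E$ and those $u^{K,t}$ with $K\subseteq L'$. Sending $e$ to $\{e\}$, with all $u^{K,t}$ equal to the generator $e$, is a morphism $T\to U$.

Let $\gamma$ be a cyclic term of $\mathcal V_q$, of arity $p$. Given $(E_1,u_1),\dots,(E_p,u_p)\in U_L$, put
\[ E=E_1\cup\dots\cup E_p,\qquad u^{K,t}=\gamma\big(u^{K,t}_{j(1)},\dots,u^{K,t}_{j(p)}\big), \]
where $j(i)$ is the first index $j$ among $i,i+1,\dots$ (modulo $p$) with $t\in E_j|_K$. A cyclic shift of the inputs shifts the arguments of $\gamma$ cyclically. The indices $j(i)$ are not affected by restriction to a set that contains $K$. So we have defined a cyclic operation of $U$.

The sizes of the $U_L$ are bounded in terms of $q$. Let $q'\ge2q$ be such a bound. If $\cX$ is $q'$-consistent, then $U$ has a solution by Lemma~\ref{lem:diagram}. Let $S_L$ be the union of the orbits in its set $E$ at $L$, and let $S_L=\emptyset$ for $|L|>2q$. Then $\cS$ is a $2q$-strategy. Let $a\in S_K$ have the $H$-orbit $t$, where $|K|\le q$. The $H$-orbits in $S_{K\cup L}$ that restrict to $t$ correspond to the $H_a$-orbits of extensions of $a$ in $S_{K\cup L}$, and these restrict to elements of $S^a_L/H_a$. So the elements $u^{K,t}$ at the sets $K\cup L$, for $|L|\le q$, show that $\cS^a/H_a$ is $q$-solvable.

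\smallskip\noindent\emph{(C3).}
Let $\cX$ be algebraic over a tuple $c$ of length at most $q$, with $X_K\neq\emptyset$ for $|K|\le q$. Let $T=\cX/H_c$, of rank $q$. The largest finite quotients $F_K$ of the $X_K$ form a diagram $F$. The group $H_c$ fixes a linear order on $F_K$ by extreme amenability, so it acts trivially on $F_K$. Hence the $\pi_K$ induce a morphism $T\to F$. Write $T_K^\lambda$ for the preimage of $\lambda\in F_K$, and define the diagram $U$ by
\[ U_K=\{\,(\lambda,u)\mid\lambda\in F_K,\ u\in W_q(T^\lambda_K)\,\}. \]
Again there is a morphism $T\to U$, and the sizes of the $U_K$ have a bound $q'\geq q$ that depends only on $q$.

Choose a large prime $p$ and a $p$-ary cyclic term $\gamma$ of $\mathcal V_q$. By Corollary~\ref{cor:cyclic}, some $p$-ary polymorphism $h$ of $(\Gamma,c)$ is cyclic on $\prod_KF_K$. Apply Theorem~\ref{thm:canon} with all tuples equal to $c$. The resulting $h'$ acts on each $F_K$ as $h$ does, and it induces a morphism $T^p\to T$. For $(\lambda_1,u_1),\dots,(\lambda_p,u_p)\in U_K$ put $\lambda=h(\lambda_1,\dots,\lambda_p)$. Let $w_i$ be the image of
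\[ u_i\otimes\dots\otimes u_p\otimes u_1\otimes\dots\otimes u_{i-1} \]
under the map induced by $h'$. As $h$ is cyclic on $F_K$, all $w_i$ lie in $W_q(T_K^\lambda)$. Sending the given tuple to $(\lambda,\gamma(w_1,\dots,w_p))$ is a cyclic operation of $U$.

If $\cX$ is $q'$-consistent, then $U$ has a solution $(\lambda_K,u_K)_K$ by Lemma~\ref{lem:diagram}. Let $Z_K=\pi_K^{-1}(\lambda_K)$ for $|K|\le q$, and $Z_K=\emptyset$ otherwise. The $u_K$ show that $\cZ$ is $q$-consistent.
\qed\end{proof}

\subsection{The dichotomy}
\begin{theorem}\label{thm:dichotomy}
Let $\Gamma$ be a locally determined $\omega$-categorical structure with a finite relational signature, not necessarily a core. Suppose that $\Gamma$ does not pp-construct $\QQ$ and that its core has a Ramsey expansion. If $\Gamma$ pp-constructs $K_3$, then $\Csp(\Gamma)$ is NP-complete. Otherwise $\Csp(\Gamma)$ is in P.
\end{theorem}
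\begin{proof}
We may replace $\Gamma$ by its core. Let $r$ witness that $\Gamma$ is locally determined. An $r$-local solution can be guessed and checked in polynomial time, so $\Csp(\Gamma)$ is in NP. This settles the first case.

In the second case, let $q$ be given by Theorem~\ref{thm:round} for $r$ and the test of Proposition~\ref{prop:algtest}. Given an instance $A$, let $T=\cX(A)/H$, of rank $q$. If $A$ is satisfiable, then $T$ has a solution and so is $q$-solvable. If $T$ is $q$-solvable, then $A$ has an $r$-local solution and so is satisfiable.

It remains to decide whether $T$ is $q$-solvable. Reject if some $T_K$ is empty. Otherwise we have a CSP instance with one variable for each set $K$ of at most $q$ elements of $A$. Identify each $K$ with $\{1,\dots,|K|\}$. Then the domains $W_q(T_K)$ come from a fixed finite list of finite algebras in $\mathcal V_q$, and the constraints are graphs of homomorphisms between them. The domain at $K$ depends only on the substructure of $A$ on $K$, so the instance can be computed in polynomial time. Its template is fixed and finite and has a Siggers polymorphism. By Theorem~\ref{thm:finite}, it can be solved in polynomial time.
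\qed\end{proof}

\section{Homogeneous structures and relation algebras}
\subsection{Application to finitely bounded homogeneous cores}
Proposition~\ref{prop:fb} and Theorems~\ref{thm:datalog} and~\ref{thm:dichotomy} give the following for the class of templates studied in~\cite{DW}.

\begin{corollary}\label{cor:main}
Let $\Gamma$ be an expansion of a finitely bounded homogeneous core $\Delta$ by finitely many first-order definable relations. Suppose that $\Gamma$ does not pp-construct $\QQ$, which is the case if $\Delta$ lacks the strict order property.
\begin{enumerate}
\item $\Csp(\Gamma)$ is solved by Datalog if and only if $\Gamma$ pp-constructs no $E_p$.
\item If $\Delta$ has a Ramsey expansion, then $\Csp(\Gamma)$ is NP-complete if $\Gamma$ pp-constructs $K_3$, and in P otherwise.
\end{enumerate}
\end{corollary}

A homogeneous structure becomes a core when we add $\ne$ and the complements of its relations. There is no restriction on arities, on definable equivalence relations, or on algebraicity.

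\begin{example}
Let $\Delta$ be the universal homogeneous metric space with distances $0,\dots,d$, with one binary relation for each distance. It is a finitely bounded core. It has a Ramsey expansion, and the partial isometries of any finite subspace extend to isometries of a larger finite subspace~\cite{Metric}. The latter property excludes the strict order property. So both parts of Corollary~\ref{cor:main} apply to all first-order expansions of $\Delta$.
\qed\end{example}

\begin{example}
Let $\mathbf A$ be a finite relation algebra with a normal representation $\Delta$. Then $\Delta$ is a finitely bounded homogeneous core, and $\Csp(\Delta)$ is the network satisfaction problem of $\mathbf A$~\cite{Normal}. If $\Delta$ does not pp-construct $\QQ$, then Corollary~\ref{cor:main} says when local consistency solves this problem. If $\Delta$ also has a Ramsey expansion, then the problem is in P or NP-complete.
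\qed\end{example}

\subsection{Discussion}
\label{sect:disc}
The assumption on $\QQ$ cannot be dropped from Theorem~\ref{thm:datalog}, because $(\mathbb Q;\,x>\min(y,z))$ is locally determined. Some finiteness assumption is needed in Theorem~\ref{thm:dichotomy}, because there are Henson digraphs with an undecidable CSP~\cite{BN}; see~\cite{BBHS} for a non-dichotomy for stable templates.

Three kinds of templates in the scope of the Bodirsky--Pinsker conjecture are not covered here. The first are those that pp-construct $\QQ$. For them Proposition~\ref{prop:clauses} can fail: in $(\mathbb Q,<,\ne)$, all clauses over the orbits $<$ and $>$ are realized. The second are reducts that are not locally determined. Proposition~\ref{prop:fb} applies to a reduct only if its core again has the automorphisms of a finitely bounded homogeneous structure. The third are cores without a Ramsey expansion. This assumption enters only through the test of Proposition~\ref{prop:algtest}, and any other consistency test that is decidable in polynomial time and accepts the satisfiable instances could replace it.

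\end{document}
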